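# Multi-solitons for nonlinear Dirac and Schrödinger equations without spectral assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any finite family of solitary waves of a nonlinear Dirac equation, with distinct velocities, is the large time asymptotic state of a solution. The waves need not be small, stable or nondegenerate, and their relative speeds are arbitrary. The solutions which converge at a given exponential rate form a manifold, whose dimension we compute.

The method also applies to Schrödinger equations. For every energy-subcritical power, it removes the large speed assumption from the construction of excited multi-solitons by Côte and Le Coz. To our knowledge, both existence problems were open.

## Introduction

This paper is about solutions of nonlinear Dirac and Schrödinger equations which split, for large times, into a finite sum of solitary waves.

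Such a solution is called a *multi-soliton*. Integrable equations have explicit ones. For other equations, the first question is whether every family of solitary waves with distinct velocities is the asymptotic state of a solution. The second is how many such solutions there are.

Our first model is the Soler equation on $\mathbb R^3$,
$$
i\partial_t\psi=D_m\psi-g(\psi^*\beta\psi)\beta\psi,\qquad D_m=-i\alpha\cdot\nabla+m\beta . \tag{NLD}
$$
Here $\alpha_1,\alpha_2,\alpha_3,\beta$ are the Dirac matrices, $m>0$, and $g$ is a smooth real function with $g(0)=0$. In the cubic case there are infinitely many standing waves $e^{-i\omega t}\phi(x)$ for each $\omega\in(0,m)$, see [CV86, BCDM88]. Lorentz transformations set them in motion. Our second model is
$$
i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad x\in\mathbb R^d . \tag{NLS}
$$
For $d\ge2$ and energy-subcritical $p$, it has infinitely many excited states besides its ground state [BL83]. We answer the first question positively for both equations. For smooth nonlinearities, we answer the second among exponentially convergent solutions.

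Multi-solitons of non-integrable equations go back to Merle [Mer90] and Martel [Mar05]. For ground states of (NLS), they were built by Martel and Merle [MM06] and by Côte, Martel and Merle [CMM11]. Their uniqueness or multiplicity was studied by Côte and Friederich [CF21] and by Combet [Com14]. For excited states, Côte and Le Coz [CLC11] assume that the relative speeds are large, so that the interaction decays faster than any error can grow. The same assumption is made in [LLT15].

For the Klein–Gordon equation, the constructions of [CMu14, BGL14] were followed by the theorem of Côte and Martel [CMa18], which allows all real bound states and all distinct velocities. Chen and Jendrej [CJ19] obtained exponential dichotomies for Klein–Gordon equations with several moving potentials. These two works and [CLC11] are the closest to ours.

Except at large speeds, these constructions use an energy which is coercive up to finitely many controlled directions. The Dirac energy has infinitely many negative directions. Moreover, the spectrum of the linearization at a Dirac wave is known only in special regimes [BC19], and it can be unstable [CGG14]. We know of no previous construction of multi-solitons for a non-integrable Dirac equation.

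Boussaid [Bou06] met the lack of coercivity when studying one small Dirac standing wave. He split the linearized flow into finitely many modes and a continuous part, which is controlled because waves of all energies leave the potential. He then obtained a stable manifold by integrating the equations of the non-dispersive modes from $t=+\infty$. This scheme is our starting point.

His decay estimates need smallness and spectral hypotheses. However, the interaction of our waves is exponentially small, so a weaker form of the escape property is enough. It says that the linearized flow is bounded modulo compact operators, and we prove it for every wave. It follows that only finitely many modes decay faster than a given exponential. We integrate these forward in time, and everything else from $t=+\infty$. The waves are then put together by factorizing the linearized operator.

Several ingredients come from elsewhere. The parametrix of Section 2 is that of Lax [Lax57]. Essential spectra were estimated by geometric optics by Koch and Tataru [KT95] and by Vishik [Vis96]. The link between dichotomies and Fredholm operators is due to Palmer [Pal84]. Inverting one potential at a time is in the spirit of the Faddeev equations and of the charge transfer models of [RSS05]. Small exponential growth rates were used to build multi-solitons of water waves in [MRT15].

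Section 1 contains the statements. Section 2 treats the linearized flow around one wave, and Section 3 the linearized operator around a sum of waves. The manifold of multi-solitons is built in Section 4. Section 5 deals with non-smooth powers in (NLS). The appendix checks our assumptions for the Dirac models.

## 1. Main results

### 1.1. The linearized flow around one wave

We split complex unknowns into real and imaginary parts, and consider
$$
\partial_tu=\mathcal Du+F(u),\qquad u(t,x)\in\mathbb R^\nu,\quad x\in\mathbb R^d,\quad d\ge1. \tag{1.1}
$$

**Assumption 1.1.** One of the following holds.

- **(D)** $\mathcal D=-\sum_kA_k\partial_k-B$, where the $A_k$ are symmetric matrices with $A_kA_l+A_lA_k=2\delta_{kl}$, and $B$ is skew-symmetric.
- **(S)** $\mathcal D=J\Delta$, where $J$ is an invertible skew-symmetric matrix.

**Assumption 1.2.** The map $F$ is $C^\infty$, with $F(0)=0$ and $DF(0)=0$.

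The group $e^{t\mathcal D}$ is unitary on $H^s$, with the norm $\|\langle D\rangle^s\cdot\|_2$. Throughout, $s\ge0$ is an integer, and solutions are understood in the sense of Duhamel's formula.

**Definition 1.1 (Localized wave).** A function $f(t,x)$ is *localized with velocity $v$* if $f(t,x)=\tilde f(t,x-vt)$, where $\tilde f(t,y)$ is smooth and periodic in $t$, and all its derivatives are $O(e^{-\kappa|y|})$ for some $\kappa>0$. In case (D) we also require $|v|<1$. A *localized wave* is a localized solution of (1.1).

This includes moving standing waves, and also breathers. If $R$ is a localized wave, the matrix $V=DF(R)$ is localized with the same velocity.

For a localized matrix $V$ with velocity $v$ and period $\tau$, let $S(t,t')$ be the propagator of $\partial_tw=\mathcal Dw+Vw$ on $H^s$. The *monodromy operator* is
$$
M=\Theta S(\tau,0),\qquad (\Theta h)(x)=h(x+v\tau).
$$
Spectra refer to the complexification of $H^s$. We write $\|\cdot\|_{\rm ess}$ for the distance to the compact operators.

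**Theorem 1.1 (Boundedness modulo compact operators).** *Under Assumption 1.1, for every localized matrix $V$,*
$$
\sup_{t\in\mathbb R}\|S(t,0)\|_{\rm ess}<\infty .
$$
*The spectrum of $M$ off the unit circle consists of isolated eigenvalues of finite algebraic multiplicity. In case (S) with $s=0$, it is enough that $\tilde V$ be continuous, periodic in $t$ and $O(e^{-\kappa|y|})$.*

**Definition 1.2 (Regular rate).** A number $\delta>0$ is *regular* if $M$ has no spectrum on the circle $|\mu|=e^{-\delta\tau}$. We then denote by $n(\delta)$ the total algebraic multiplicity of the eigenvalues inside this circle.

By Theorem 1.1, $n(\delta)$ is finite and the non-regular rates form a discrete subset of $(0,\infty)$.

### 1.2. The manifold of multi-solitons

For $\delta>0$ and $T\ge0$, let $\mathcal X_T$ be the space of functions $f:[T,\infty)\to H^s$ with finite norm $\|f\|_{\mathcal X_T}=\|e^{\delta t}f\|_{L^2H^s}$. Let $\mathcal Y_T$ be the space of continuous ones with finite norm
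$$
\|f\|_{\mathcal Y_T}=\|e^{\delta t}f\|_{L^2H^s}+\|e^{\delta t}f\|_{L^\infty H^s}.
$$

**Theorem 1.2 (Multi-solitons).** *Suppose that Assumptions 1.1 and 1.2 hold and that $s>d/2$. Let $R_1,\dots,R_N$, $N\ge2$, be localized waves with distinct velocities $v_j$ and a common decay rate $\kappa$. Set*
$$
R=\sum_jR_j,\qquad \delta_0=\kappa\min_{j\ne k}|v_j-v_k| .
$$
*Let $\delta\in(0,\delta_0)$ be regular for each $DF(R_j)$. Then, for all large $T$,*
$$
\mathcal M_T=\{\eta\in\mathcal Y_T:\ \|\eta\|_{\mathcal Y_T}<1,\ R+\eta\text{ solves (1.1) on }[T,\infty)\}
$$
*is a nonempty $C^1$ submanifold of $\mathcal Y_T$, of dimension $n_1(\delta)+\dots+n_N(\delta)$. If this number is zero, $\mathcal M_T$ is a single point.*

*In particular, for every $\delta<\delta_0$ there is a solution with $\|u(t)-R(t)\|_{H^s}=O(e^{-\delta t})$ as $t\to+\infty$.*

In the next statement we identify solutions which agree for large times.

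**Corollary 1.1 (Uniqueness).** *In this setting, there is exactly one solution converging exponentially to $R$ in $H^s$ if and only if none of the $N$ monodromy operators has an eigenvalue in the open unit disc.*

For the Soler equation we obtain the following.

**Corollary 1.2 (Dirac multi-solitons).** *Let $e^{-i\omega_jt}\phi_j$, $1\le j\le N$, be any standing waves of (NLD) with $|\omega_j|<m$ and $\phi_j\in H^1\cap L^\infty$. Let $R_j$ be obtained from them by translations and by Lorentz boosts of distinct velocities $|v_j|<1$. For every $s\ge2$ there are $T,\delta>0$ and a solution $\psi\in C([T,\infty);H^s)$ of (NLD) such that*
$$
\Big\|\psi(t)-\sum_jR_j(t)\Big\|_{H^s}\le e^{-\delta t}.
$$

The appendix shows that Theorem 1.2 also covers Klein–Gordon and Dirac–Klein–Gordon equations with a massive scalar field.

The nonlinearity of (NLS) is smooth only for odd $p$. This restriction is not needed for existence.

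**Theorem 1.3 (Excited multi-solitons with arbitrary speeds).** *Let $d\ge1$, $p>1$ and $(d-2)p<d+2$. For $1\le j\le N$, let $\omega_j>0$ and let $Q_j\in H^1(\mathbb R^d;\mathbb C)$ be any solution of*
$$
-\Delta Q_j+\omega_jQ_j=|Q_j|^{p-1}Q_j .
$$
*Given $x_j\in\mathbb R^d$, $\vartheta_j\in\mathbb R$ and distinct $v_j\in\mathbb R^d$, set*
$$
R_j(t,x)=e^{i(v_j\cdot x/2-|v_j|^2t/4+\omega_jt+\vartheta_j)}Q_j(x-v_jt-x_j).
$$
*Then there are $T,\gamma,C>0$ and a solution $u\in C([T,\infty);H^1)$ of (NLS) such that*
$$
\Big\|u(t)-\sum_jR_j(t)\Big\|_{H^1}\le Ce^{-\gamma t}.
$$

These theorems allow embedded eigenvalues, threshold resonances, degenerate kernels and linear instabilities. They do not cover equal velocities or algebraically decaying waves, and they do not classify solutions converging more slowly than every exponential.

## 2. Proof of Theorem 1.1: escape of high frequencies

Fix a real even function $\chi\in C_c^\infty(\mathbb R^d)$ with $0\le\chi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Set
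$$
P_{\le\Lambda}=\chi(D/\Lambda),\qquad P_{>\Lambda}=1-P_{\le\Lambda},\qquad V^L(t,x)=\chi\Big(\frac{x-vt}L\Big)V(t,x).
$$
Then
$$
\sup_t\|V(t)-V^L(t)\|_{\mathcal B(H^s)}\to0\quad\text{as }L\to\infty. \tag{2.1}
$$
By Gronwall's lemma, $\|S(t,t')\|\le e^{C|t-t'|}$. We shall use that the integral, over a bounded interval, of a strongly continuous family of compact operators is compact. To see this, apply it to a weakly null sequence and use dominated convergence.

### 2.1. Step 1: The Schrödinger case

In a suitable orthonormal basis, $e^{t\mathcal D}$ is a direct sum of groups $e^{ict\Delta}$ with $c\ne0$. The local smoothing estimate [CS88, KPV91] states that, for $\Lambda,\rho\ge1$ and $y\in\mathbb R^d$,
$$
\|e^{it\Delta}P_{>\Lambda}h\|_{L^2(\mathbb R\times B(y,\rho))}\le C(\rho/\Lambda)^{1/2}\|h\|_2 . \tag{2.2}
$$
With Leibniz's rule, it gives for every bounded interval $I$
$$
\|V^L(t)e^{t\mathcal D}P_{>\Lambda}h\|_{L^2(I;H^s)}\le C(L,|I|)\,\Lambda^{-1/2}\|h\|_{H^s}. \tag{2.3}
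$$
Now
$$
S(t,0)-e^{t\mathcal D}=\int_0^tS(t,t')V(t')e^{t'\mathcal D}\,dt'. \tag{2.4}
$$
By (2.1) and (2.3), this operator is a norm limit of the operators
$$
\int_0^tS(t,t')V^L(t')P_{\le\Lambda}e^{t'\mathcal D}\,dt'.
$$
These are compact, because $V^L(t')P_{\le\Lambda}$ is. Hence $\|S(t,0)\|_{\rm ess}\le1$. For $s=0$, no derivative of $V$ has been used.

### 2.2. Step 2: The Dirac case

Here there is no smoothing, and (2.4) need not be compact. Fix $t$ and set $\chi_L(x)=\chi(x/L)$. We estimate $S(t,0)(1-\chi_L)$ and $S(t,0)\chi_L$ separately.

The free flow has propagation speed one. So $e^{t'\mathcal D}(1-\chi_L)h$ vanishes for $|x|<L-|t|$ when $|t'|\le|t|$. By (2.4) and the decay of $V$,
$$
\|(S(t,0)-e^{t\mathcal D})(1-\chi_L)\|\to0\quad\text{as }L\to\infty .
$$
We may therefore fix $L=L(t)\ge1$ such that
$$
\|S(t,0)(1-\chi_L)\|\le C_s, \tag{2.5}
$$
with $C_s$ independent of $t$.

For the other part we use geometric optics. Write
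$$
A(\xi)=\sum_k\xi_kA_k,\qquad \omega=\xi/|\xi|,\qquad \Pi_\pm=\tfrac12(1\pm A(\omega)).
$$
The $\Pi_\pm$ are complementary orthogonal projections. The anticommutation relations give
$$
A(\xi)\Pi_\pm=\pm|\xi|\Pi_\pm,\qquad \Pi_\pm A_k\Pi_\pm=\pm\omega_k\Pi_\pm . \tag{2.6}
$$
Let $\mathcal L=\partial_t-\mathcal D-V$. For a matrix function $a$,
$$
\mathcal L\big(e^{i(x\cdot\xi\mp t|\xi|)}a\big)=e^{i(x\cdot\xi\mp t|\xi|)}\big[i(A(\xi)\mp|\xi|)a+\mathcal La\big]. \tag{2.7}
$$
Define $a_\pm(t,x,\omega)$ by the transport equation
$$
(\partial_t\pm\omega\cdot\nabla_x)a_\pm=\Pi_\pm(V-B)a_\pm,\qquad a_\pm|_{t=0}=\chi_L\Pi_\pm .
$$
It is smooth, supported in $|x|\le2L+|t|$, and satisfies $a_\pm=\Pi_\pm a_\pm$. By (2.6), $\Pi_\pm\mathcal La_\pm=0$.

Since $B$ is skew-symmetric, only $V$ can make $a_\pm$ grow along a ray. Every ray leaves the potential, because $|\omega-v|\ge1-|v|$. More precisely,
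$$
|a_\pm|\le e^{b_0},\qquad b_0=\sup_{x,\omega}\int_{\mathbb R}|V(t',x+t'\omega)|\,dt'\le\frac{C}{\kappa(1-|v|)} . \tag{2.8}
$$
This bound depends neither on $t$ nor on $L$.

Set $b_\pm=\pm(2i|\xi|)^{-1}\mathcal La_\pm$. Then $b_\pm=\Pi_\mp b_\pm$, so that $i(A(\xi)\mp|\xi|)b_\pm=-\mathcal La_\pm$. Define
$$
E(t)=\sum_\pm\operatorname{Op}\big((1-\chi(\xi))(a_\pm+b_\pm)\big)\,e^{\mp it|D|}.
$$
By (2.7),
$$
\mathcal LE(t)=\sum_\pm\operatorname{Op}\big((1-\chi(\xi))\mathcal Lb_\pm\big)\,e^{\mp it|D|}.
$$
The symbols $(1-\chi)b_\pm$ and $(1-\chi)\mathcal Lb_\pm$ have order $-1$ and compact support in $x$. Thus $\mathcal LE(t')$ and $E(0)-\chi_L$ are compact on $H^s$. By Duhamel's formula, $S(t,0)\chi_L-E(t)$ is compact.

It remains to recall that, for a symbol $a$ of order zero with compact support in $x$,
$$
\|\operatorname{Op}(a)\|_{\rm ess}\le\sup|a| .
$$
Indeed, conjugation by $\langle D\rangle^s$ changes $\operatorname{Op}(a)$ by a compact operator, so we may work in $L^2$. If $c>\sup|a|$ and $q=(c^2-a^*a)^{1/2}$, the symbolic calculus shows that
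$$
\operatorname{Op}(a)^*\operatorname{Op}(a)+\operatorname{Op}(q)^*\operatorname{Op}(q)-c^2
$$
is compact. This gives the claim. Together with (2.5) and (2.8), we obtain
$$
\|S(t,0)\|_{\rm ess}\le C_s+2e^{b_0}.
$$

### 2.3. Step 3: End of the proof

Periodicity gives $S(t+\tau,t'+\tau)=\Theta^{-1}S(t,t')\Theta$. Hence
$$
S(k\tau,0)=\Theta^{-k}M^k,\qquad k\in\mathbb Z. \tag{2.9}
$$
Since $\Theta$ is unitary, $\sup_{k\in\mathbb Z}\|M^k\|_{\rm ess}<\infty$. Thus $M$ and $M^{-1}$ have spectral radius at most one in the Calkin algebra, and $M-\mu$ is Fredholm for $|\mu|\ne1$. It is invertible for $\mu=0$ and for large $|\mu|$. The analytic Fredholm theorem, applied inside and outside the unit circle, ends the proof. ∎

## 3. The linearized operator around a sum of waves

In this section $V_1,\dots,V_N$ are matrices as in Theorem 1.1, with distinct velocities, and $V=\sum_jV_j$. The rate $\delta>0$ is regular for each $V_j$. All constants are independent of $T$.

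Define
$$
G_0f(t)=-\int_t^\infty e^{(t-t')\mathcal D}f(t')\,dt',\qquad K_j=V_jG_0 .
$$
By Young's inequality, $G_0$ is bounded from $\mathcal X_T$ to $\mathcal Y_T$. For $f\in\mathcal X_T$,
$$
G_0f\ \text{ is the only solution in }\mathcal X_T\text{ of }\ \partial_t\eta=\mathcal D\eta+f, \tag{3.1}
$$
because the difference of two solutions has constant norm.

### 3.1. One wave

**Lemma 3.1.** *The operator $1-K_j$ on $\mathcal X_T$ has a right inverse $\Gamma_j$ with $\|\Gamma_j\|\le C$. Its kernel has dimension $n_j(\delta)$.*

*Proof.* We drop the index $j$. Let $P$ be the Riesz projection of $M$ for the disc $|\mu|<e^{-\delta\tau}$. It is real and has rank $n(\delta)$. By the spectral radius formula, there is $\varepsilon>0$ such that, for $k\ge0$,
$$
\|M^kP\|\le Ce^{-(\delta+\varepsilon)k\tau},\qquad \|M^{-k}(1-P)\|\le Ce^{(\delta-\varepsilon)k\tau}.
$$
Set $P(t)=S(t,0)PS(0,t)$. With $k=\lfloor t/\tau\rfloor$ and $l=\lfloor t'/\tau\rfloor$, (2.9) gives
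$$
S(t,t')P(t')=S(t,k\tau)\,\Theta^{-k}M^{k-l}P\,\Theta^l\,S(l\tau,t').
$$
The same formula holds for $1-P$. Therefore
$$
\begin{aligned}
\|S(t,t')P(t')\|&\le Ce^{-(\delta+\varepsilon)(t-t')}&&\text{for } t\ge t',\\
\|S(t,t')(1-P(t'))\|&\le Ce^{(\delta-\varepsilon)(t'-t)}&&\text{for } t\le t'.
\end{aligned}\tag{3.2}
$$

For $f\in\mathcal X_T$, put
$$
\eta(t)=\int_T^tS(t,t')P(t')f(t')\,dt'-\int_t^\infty S(t,t')(1-P(t'))f(t')\,dt'.
$$
Then $\partial_t\eta=\mathcal D\eta+V\eta+f$, and by (3.2)
$$
e^{\delta t}\|\eta(t)\|_{H^s}\le C\int_T^\infty e^{-\varepsilon|t-t'|}e^{\delta t'}\|f(t')\|_{H^s}\,dt'.
$$
So $\|\eta\|_{\mathcal X_T}\le C\|f\|_{\mathcal X_T}$, and $\eta=G_0(V\eta+f)$ by (3.1). Hence $\Gamma f=V\eta+f$ defines a bounded right inverse of $1-VG_0$.

The map $G_0$ sends the kernel of $1-VG_0$ bijectively onto the space of solutions $\eta(t)=S(t,T)\eta(T)$ which belong to $\mathcal X_T$. Its inverse is $\eta\mapsto V\eta$. If $\eta(T)\in\operatorname{Ran}P(T)$, then $\eta\in\mathcal X_T$ by (3.2). Conversely, (3.2) gives
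$$
\|(1-P(T))\eta(T)\|_{H^s}\le Ce^{(\delta-\varepsilon)(t-T)}\|\eta(t)\|_{H^s}.
$$
If $\eta\in\mathcal X_T$, the right side tends to zero along a sequence $t\to\infty$. The kernel is thus isomorphic to $\operatorname{Ran}P(T)$. ∎

### 3.2. Decoupling of two waves

**Lemma 3.2.** *For $j\ne k$, $\|V_jG_0V_k\|_{\mathcal B(\mathcal X_T)}\to0$ as $T\to\infty$.*

*Proof.* The part $t'-t\ge\ell$ of the integral defining $G_0$ has norm at most $\delta^{-1}e^{-\delta\ell}$. By this and (2.1), it suffices to fix $L$ and $\ell$ and to prove that
$$
Zh(t)=\int_t^{t+\ell}e^{\delta(t-t')}V_j^L(t)\,e^{(t-t')\mathcal D}\,V_k^L(t')h(t')\,dt'
$$
tends to zero in norm on $L^2([T,\infty);H^s)$. In this integral, the distance between the supports of $V_j^L(t)$ and $V_k^L(t')$ is at least
$$
\rho_T=|v_j-v_k|T-|v_k|\ell-4L,
$$
which tends to infinity.

In case (D), finite propagation speed gives $Z=0$ as soon as $\rho_T>\ell$.

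In case (S), insert $P_{\le\Lambda}+P_{>\Lambda}$ next to the free group, and write $Z=Z_\le+Z_>$. By the Cauchy–Schwarz inequality, Fubini's theorem and (2.3),
$$
\|Z_>h\|^2\le\ell\int_T^\infty\!\!\int_{t'-\ell}^{t'}\big\|V_j^L(t)e^{t\mathcal D}P_{>\Lambda}\,e^{-t'\mathcal D}V_k^L(t')h(t')\big\|_{H^s}^2\,dt\,dt'\le\frac{C(L,\ell)}\Lambda\|h\|^2 .
$$
For fixed $\Lambda$, the convolution kernels of $e^{t\mathcal D}P_{\le\Lambda}$, $|t|\le\ell$, are bounded in the Schwartz space. Only their restrictions to $|x|\ge\rho_T$ contribute to $Z_\le$, and the $L^1$ norms of these restrictions tend to zero. So $\|Z_\le\|\to0$. We let $T\to\infty$, and then $\Lambda\to\infty$. ∎

### 3.3. Factorization

**Proposition 3.1.** *For all large $T$, the operator $1-VG_0$ on $\mathcal X_T$ has a right inverse $\Gamma$ with $\|\Gamma\|\le C$. The space*
$$
\mathcal K_T=\{\eta\in\mathcal Y_T:\ \eta=G_0V\eta\}
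$$
*has dimension $\sum_jn_j(\delta)$.*

*Proof.* Let $\Pi=(1-K_1)\cdots(1-K_N)$. Expanding the product gives
$$
1-VG_0=\Pi+\mathcal R ,
$$
where each term of $\mathcal R$ contains a factor $K_jK_k=(V_jG_0V_k)G_0$ with $j\ne k$. By Lemma 3.2, $\|\mathcal R\|\to0$ as $T\to\infty$.

By Lemma 3.1, $\Gamma_0=\Gamma_N\cdots\Gamma_1$ is a uniformly bounded right inverse of $\Pi$. Since each factor of $\Pi$ is onto, $\dim\ker\Pi=\sum_jn_j(\delta)$. For large $T$ we have $\|\mathcal R\Gamma_0\|\le1/2$, and we take
$$
\Gamma=\Gamma_0(1+\mathcal R\Gamma_0)^{-1}.
$$

Both $\Pi$ and $1-VG_0$ map $\operatorname{Ran}\Gamma_0$ bijectively onto $\mathcal X_T$. Their kernels are therefore complements of the same subspace, and have the same dimension. Finally, $G_0$ maps $\ker(1-VG_0)$ bijectively onto $\mathcal K_T$, with inverse $\eta\mapsto V\eta$. ∎

## 4. Proof of Theorem 1.2: construction of the manifold

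Set $V_j=DF(R_j)$, $V=\sum_jV_j$, and
$$
\mathcal E=F(R)-\sum_jF(R_j),\qquad \mathcal N(\eta)=F(R+\eta)-F(R)-V\eta .
$$
The function $R+\eta$ solves (1.1) if and only if
$$
\partial_t\eta=\mathcal D\eta+V\eta+\mathcal E+\mathcal N(\eta). \tag{4.1}
$$

### 4.1. Step 1: The interaction and the nonlinear term

Let $H$ be smooth with $H(0)=0$, and write $R_{<k}=\sum_{j<k}R_j$. Then
$$
H(R)-\sum_jH(R_j)=\sum_k\int_0^1\!\!\int_0^1D^2H(aR_{<k}+bR_k)[R_{<k},R_k]\,da\,db .
$$
Each derivative of this function is bounded by
$$
C\sum_{j\ne k}e^{-\kappa|x-v_jt|}e^{-\kappa|x-v_kt|}.
$$
For $0<\kappa'<\kappa$, each term is at most $e^{-\kappa'|v_j-v_k|t}e^{-(\kappa-\kappa')|x-v_jt|}$. Taking $H=F$ and $H=DF$, we obtain for any $\delta_1\in(\delta,\delta_0)$
$$
\|\mathcal E(t)\|_{H^s}+\|DF(R(t))-V(t)\|_{H^s}\le Ce^{-\delta_1t}. \tag{4.2}
$$
In particular, $\|\mathcal E\|_{\mathcal X_T}\to0$ as $T\to\infty$.

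Let $\mathcal B$ be the open unit ball of $\mathcal Y_T$. Since $s>d/2$, the space $H^s$ is an algebra, and $h\mapsto DF(h)$ is Lipschitz on its bounded sets. Hence $\mathcal N:\mathcal B\to\mathcal X_T$ is $C^1$, with
$$
D\mathcal N(\eta)w=(DF(R+\eta)-V)w .
$$
For $\eta\in\mathcal B$ we have $\|\eta(t)\|_{H^s}\le e^{-\delta t}$. With (4.2), this gives
$$
\mathcal N(0)=0,\qquad \|D\mathcal N(\eta)\|_{\mathcal B(\mathcal Y_T,\mathcal X_T)}\le Ce^{-\delta T}. \tag{4.3}
$$

### 4.2. Step 2: The fixed point

Let $G=G_0\Gamma$, with $\Gamma$ from Proposition 3.1. It maps $\mathcal X_T$ to $\mathcal Y_T$ with a bound independent of $T$, and $Gf=G_0(VGf+f)$. By (3.1), a function $\eta\in\mathcal B$ solves (4.1) if and only if
$$
\Psi(\eta):=\eta-G\big(\mathcal E+\mathcal N(\eta)\big)\in\mathcal K_T .
$$
For large $T$, (4.2) and (4.3) give
$$
\|G\mathcal E\|_{\mathcal Y_T}\le\tfrac14,\qquad \|D\Psi-1\|\le\tfrac12\ \text{ on }\mathcal B .
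$$
Since $\mathcal B$ is convex, $\Psi$ is a $C^1$ diffeomorphism of $\mathcal B$ onto an open set. This set contains $0$, because $\eta\mapsto G(\mathcal E+\mathcal N(\eta))$ is a contraction of the closed ball of radius $1/2$.

Therefore $\mathcal M_T=\Psi^{-1}(\mathcal K_T)$ is a nonempty $C^1$ submanifold of dimension $\dim\mathcal K_T=\sum_jn_j(\delta)$. It is one point if $\mathcal K_T=\{0\}$. The last assertion of the theorem follows because regular rates are dense. ∎

*Proof of Corollary 1.1.* Suppose that no monodromy operator has an eigenvalue in the open unit disc. Then every $\delta>0$ is regular and all $n_j(\delta)$ vanish. Let $u_1,u_2$ be solutions with $\|u_i-R\|_{H^s}=O(e^{-\gamma t})$, and take $\delta<\min(\gamma,\delta_0)$. For large $T$, both $u_i-R$ belong to $\mathcal M_T$, so they coincide.

If there is such an eigenvalue, then $\mathcal M_T$ has positive dimension for a small regular $\delta$. Its elements differ at all times $t\ge T$, by uniqueness for the Cauchy problem in $H^s$. ∎

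## 5. Proof of Theorem 1.3: non-smooth powers

Here $\mathcal D=i\Delta$ and $F(z)=i|z|^{p-1}z$ on $\mathbb C=\mathbb R^2$. We may assume $N\ge2$. We keep the notation $R,V_j,V,\mathcal E$ of Section 4, and we use Sections 2 and 3 with $s=0$. As in [Kat87], we shall contract in a weak norm on a ball of a strong one.

### 5.1. Step 1: The interaction

By [Caz03, Theorem 8.1.1], $Q_j$ is $C^2$, and $Q_j$ and $\nabla Q_j$ decay exponentially. Let $\theta=\min(1,p-1)$. For $a$ in a bounded set,
$$
|DF(a+b)-DF(a)|\le C(|b|^\theta+|b|^{p-1}). \tag{5.1}
$$
In the frame $y=x-v_jt$, the wave $R_j$ is periodic in time. So $V_j$ satisfies the last hypothesis of Theorem 1.1. Moreover, $V$ is $\theta$-Hölder continuous in $x$, uniformly in $t$.

We have
$$
\mathcal E=\sum_j\int_0^1\big(DF(aR)-DF(aR_j)\big)R_j\,da,\qquad 
\nabla\mathcal E=\sum_j\big(DF(R)-DF(R_j)\big)\nabla R_j .
$$
Let $v_*=\min_{j\ne k}|v_j-v_k|$. On the ball $|x-v_jt|<v_*t/2$, the other waves are uniformly exponentially small in $t$. Outside this ball, $R_j$ and $\nabla R_j$ are exponentially small in $L^2\cap L^\infty$. By (5.1), there is $\delta_1>0$ such that
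$$
\|\mathcal E(t)\|_{H^1}+\|DF(R(t))-V(t)\|_\infty\le Ce^{-\delta_1t}. \tag{5.2}
$$
We fix $\delta\in(0,\delta_1)$ regular for all the $V_j$, and set $\gamma=\theta\delta/2$.

### 5.2. Step 2: The linear estimate

Let $r=p+1$ and $2/q=d(1/2-1/r)$. Then $q>2$ and $H^1\subset L^r$. For an interval $I$ of length one, set
$$
\|w\|_{\mathsf S(I)}=\|w\|_{L^\infty(I;L^2)}+\|w\|_{L^q(I;L^r)}+\sup_{y,\ \Lambda\ge1}\Lambda^{1/2}\|P_{>\Lambda}w\|_{L^2(I\times B(y,1))},
$$
and $\mathsf N(I)=L^1(I;L^2)+L^{q'}(I;L^{r'})$.

By the Strichartz estimates [Caz03, Section 2.3] and (2.2), the free group maps $L^2$ to $\mathsf S(I)$, and $f\mapsto\int_Ie^{-it\Delta}f\,dt$ maps $\mathsf N(I)$ to $L^2$. The Duhamel operator on $I$ maps $\mathsf N(I)$ to $\mathsf S(I)$. For the last term of the norm, this follows from Minkowski's inequality and from the Christ–Kiselev lemma [CK01], which applies because $q'<2$.

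Take $T$ to be an integer and let $I_n=[n,n+1]$. For $a>0$, set
$$
\|w\|_{\mathsf S_a}^2=\sum_{n\ge T}e^{2an}\|w\|_{\mathsf S(I_n)}^2,
$$
and define $\mathsf N_a$ in the same way. We have
$$
\|G_0f\|_{\mathsf S(I_n)}\le C\sum_{k\ge n}\|f\|_{\mathsf N(I_k)} .
$$
Hence $G_0$ is bounded from $\mathsf N_a$ to $\mathsf S_a$, uniformly in $T$. Also $\mathsf S_\delta\subset\mathcal X_T\subset\mathsf N_\delta$, with uniform bounds.

The potential $V$ need not preserve $H^1$, so we replace it by the operator
$$
\widetilde Vw=(P_{\le\Lambda}V)\,P_{\le\Lambda}w .
$$
It satisfies
$$
\|\widetilde Vw\|_2\le C\|w\|_2,\qquad \|\nabla(\widetilde Vw)\|_2+\|\widetilde V\nabla w\|_2\le C\Lambda\|w\|_2 . \tag{5.3}
$$
Write
$$
(V-\widetilde V)w=VP_{>\Lambda}w+(P_{>\Lambda}V)P_{\le\Lambda}w .
$$
For the first term, we cover $\mathbb R^d$ by unit balls and use the decay of $V$. For the second, we use $\|P_{>\Lambda}V\|_\infty\le C\Lambda^{-\theta}$. We obtain
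$$
\|(V-\widetilde V)w\|_{L^2(I_n\times\mathbb R^d)}\le\varepsilon_\Lambda\|w\|_{\mathsf S(I_n)},\qquad \varepsilon_\Lambda=C(\Lambda^{-1/2}+\Lambda^{-\theta}). \tag{5.4}
$$

It follows that $\|(V-\widetilde V)G_0\|_{\mathcal B(\mathcal X_T)}\le C\varepsilon_\Lambda$. By Proposition 3.1 and a Neumann series, $1-\widetilde VG_0$ has a right inverse $\widetilde\Gamma$ on $\mathcal X_T$, bounded uniformly for large $\Lambda$ and $T$. Set
$$
\widetilde G=G_0+G_0\widetilde\Gamma\,\widetilde VG_0 .
$$
Since $\widetilde\Gamma=1+\widetilde VG_0\widetilde\Gamma$, we have
$$
\widetilde Gf=G_0(\widetilde V\widetilde Gf+f),\qquad \|\widetilde Gf\|_{\mathsf S_\delta}\le C\|f\|_{\mathsf N_\delta}, \tag{5.5}
$$
with $C$ independent of large $\Lambda$ and $T$.

### 5.3. Step 3: The fixed point

The set
$$
\mathcal Z=\{\eta:\ \|\eta\|_{\mathsf S_\delta}\le1,\ \|\nabla\eta\|_{\mathsf S_\gamma}\le1\}
$$
is convex. It is complete for the distance of $\mathsf S_\delta$, since the second norm is lower semicontinuous for convergence of distributions. Its elements satisfy
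$$
\|\eta(t)\|_2\le Ce^{-\delta t},\qquad \|\eta(t)\|_{H^1}\le Ce^{-\gamma t}. \tag{5.6}
$$
Define
$$
H(\eta)=F(R+\eta)-\sum_jF(R_j),\qquad \Phi(\eta)=\widetilde G\big(H(\eta)-\widetilde V\eta\big).
$$
Below, $o(1)$ denotes a quantity which tends to zero as $T\to\infty$ for fixed $\Lambda$, uniformly on $\mathcal Z$. The constants $C$ depend on neither $T$ nor $\Lambda$.

By (5.1), for every $\varepsilon>0$,
$$
|DF(R+\eta)-DF(R)|\le\varepsilon+C_\varepsilon|\eta|^{p-1}.
$$
Hölder's inequality gives $\||\eta|^{p-1}w\|_{r'}\le\|\eta\|_r^{p-1}\|w\|_r$. With (5.2), (5.4) and (5.6), we deduce that for $\eta\in\mathcal Z$
$$
\|(DF(R+\eta)-\widetilde V)w\|_{\mathsf N(I_n)}\le(\varepsilon_\Lambda+o(1))\|w\|_{\mathsf S(I_n)}. \tag{5.7}
$$
Therefore
$$
\|\Phi(\eta_1)-\Phi(\eta_2)\|_{\mathsf S_\delta}\le C(\varepsilon_\Lambda+o(1))\|\eta_1-\eta_2\|_{\mathsf S_\delta},\qquad \|\Phi(0)\|_{\mathsf S_\delta}=o(1). \tag{5.8}
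$$
For large $\Lambda$, and then large $T$, the Lipschitz constant is at most $1/2$ and $\|\Phi(\eta)\|_{\mathsf S_\delta}\le1$ on $\mathcal Z$.

It remains to estimate the gradient of $\zeta=\Phi(\eta)$. By (5.5),
$$
\zeta=G_0\big(\widetilde V(\zeta-\eta)+H(\eta)\big). \tag{5.9}
$$
The gradient of the function in parentheses is the sum of four terms:
$$
\big[\nabla(\widetilde V(\zeta-\eta))+\widetilde V\nabla\eta\big]+\nabla\mathcal E+\big(DF(R+\eta)-\widetilde V\big)\nabla\eta+\big(DF(R+\eta)-DF(R)\big)\nabla R .
$$
We estimate them in $\mathsf N_\gamma$.

- By (5.3), the first is at most $C\Lambda e^{-(\delta-\gamma)T}=o(1)$.
- By (5.2), the second is $o(1)$.
- By (5.7), the third is at most $\varepsilon_\Lambda+o(1)$.
- For the fourth we use (5.1). By (5.6),
$$
\||\eta|^\theta\nabla R\|_2\le C\|\eta\|_2^\theta\le Ce^{-2\gamma t}.
$$
This suffices if $p\le2$. If $p>2$, we also use
$$
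\||\eta|^{p-1}\nabla R\|_{r'}\le C\|\eta\|_r^{p-1}\le Ce^{-(p-1)\gamma t},
$$
where $(p-1)\gamma>\gamma$. In both cases the fourth term is $o(1)$.

Thus $\|\nabla\zeta\|_{\mathsf S_\gamma}\le C(\varepsilon_\Lambda+o(1))$. We fix $\Lambda$ large and then $T$ large, so that this is at most one. Then $\Phi$ is a contraction of $\mathcal Z$.

By (5.9), its fixed point satisfies $\eta=G_0H(\eta)$. Since $H(\eta)$ and $\nabla H(\eta)$ belong to $\mathsf N_\gamma$, the Strichartz estimates give $\eta\in C([T,\infty);H^1)$. So $u=R+\eta$ solves (NLS), and (5.6) is the required bound. ∎

## Appendix. The Dirac models

*Proof of Corollary 1.2.* On $\mathbb C^4=\mathbb R^8$, equation (NLD) has the form (1.1) in case (D), with
$$
A_k=\alpha_k,\qquad B=im\beta,\qquad F(\psi)=ig(\psi^*\beta\psi)\beta\psi .
$$
We must check that each $R_j$ is localized. The profile satisfies
$$
(D_m-\omega)\phi=W\phi,\qquad W=g(\phi^*\beta\phi)\beta .
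$$
The operator $(D_m-\omega)^{-1}$ gains one derivative, and smooth functions vanishing at zero act on $H^k\cap L^\infty$. Hence $\phi\in H^k$ for all $k$, and $W\to0$ at infinity.

Let $0<a<m-|\omega|$ and $w=e^{a\min(\langle x\rangle,L)}$. Then
$$
(m-|\omega|)\|w\phi\|_2\le\|(D_m-\omega)(w\phi)\|_2\le a\|w\phi\|_2+\|Ww\phi\|_2 .
$$
We absorb the part of the last term where $|W|\le(m-|\omega|-a)/2$, and let $L\to\infty$. This gives $e^{a\langle x\rangle}\phi\in L^2$. Interpolating on unit balls with the $H^k$ bounds, we find that all derivatives of $\phi$ are $O(e^{-a|x|/2})$.

Let $\lambda=(1-|v|^2)^{-1/2}$ and $y=x-vt$. The boosted wave is
$$
\Sigma_v\,e^{-i\omega t/\lambda}\,e^{i\omega\lambda v\cdot y}\,\phi(y_\perp+\lambda y_\parallel),
$$
where $\Sigma_v$ is a constant matrix and $y_\parallel$, $y_\perp$ are the components of $y$ along and across $v$. It is localized with velocity $v$, and so are its translates. Theorem 1.2 applies. ∎

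*Klein–Gordon fields.* Suppose that the system also contains an equation
$$
(\partial_t^2-\Delta+\mu^2)\varphi=f(\varphi,\psi),\qquad \mu>0,
$$
with $f$ smooth and vanishing to second order at the origin. The Dirac–Klein–Gordon system [EGS96] is an example.

Choose matrices $A_k$ as in (D) and a unit vector $e$, and write $A(\partial)=\sum_kA_k\partial_k$. Replace this equation by
$$
\partial_tU+A(\partial)U=\mu U',\qquad \partial_tU'-A(\partial)U'=-\mu U+\mu^{-1}f(U\cdot e,\psi)\,e ,
$$
and replace $\varphi$ by $U\cdot e$ in the other equations. The new system satisfies (D). A localized wave of the original system gives one of the new system, with $U=\varphi e$ and $U'=\mu^{-1}(\partial_t+A(\partial))U$.

For the solution given by Theorem 1.2, we have $(\partial_t^2-\Delta+\mu^2)U=fe$. The components of $U$ orthogonal to $e$ thus solve the free Klein–Gordon equation. Their energy tends to zero, so they vanish. Hence $\varphi=U\cdot e$ gives a multi-soliton of the original system.
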